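# The best exponent in the Subspace Theorem for points of bounded degree.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field and $H_1,\dots,H_q$ hyperplanes of $\mathbb P^n_K$ in general position. We determine how well they can be approximated by a point of degree $\delta$ over $K$, when one conjugate of the point is tested at each of finitely many places: the best exponent is $n(\delta+1)$. For $n=1$ this is Schmidt's theorem on approximation by algebraic numbers of given degree, and for $\delta=1$ it is a theorem of Ru and Wong. With $t$ conjugates at each place we obtain $n(\delta+t)$, which is optimal when $t$ divides $\delta$. Outside finitely many hyperplanes, one conjugate at each place also admits the exponent $(n+1)\delta$.

*2020 Mathematics Subject Classification:* 11J87, 11J68, 11J97, 14G40.

## 1 Introduction.

Roth's theorem [Ro] has two classical extensions. In the first, one approximates by algebraic numbers of degree $\delta$, whose field is allowed to vary. Wirsing [Wi] obtained the exponent $2\delta$, and Schmidt [Sc1] found the best one, $\delta+1$. In the second, one approximates hyperplanes of $\mathbb P^n$ by rational points. The Subspace Theorem gives the exponent $n+1$ outside finitely many hyperplanes. Using Nochka's weights [No], Ru and Wong [RW] showed that $2n$ is the best exponent with only finitely many exceptional points.

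It is hard to combine the two, because no fixed number field contains the approximating points. Schlickewei [Sl2] conjectured that some exponent depending only on $n$ and $\delta$ exists. Levin [Le] proved this, even with all conjugates counted, by passing to a symmetric power of $\mathbb P^n$. His exponent has order $(n\delta)^2$.

On the symmetric power one meets divisors in subgeneral position on an arbitrary subvariety, and Nochka's linear algebra no longer applies. Quang's inequality [Qu] holds there, but is again quadratic. Heier and Levin [HL] come within a factor $3/2$ of Nochka's constant for hypersurfaces of a projective space, through a Bézout property which arbitrary varieties lack.

In this paper we find the best exponent. Let $K$ be a number field and $S$ a finite set of places. For a point $P$ of degree $\delta$ over $K$ put $h_K(P)=\delta\,h(P)$, where $h$ is the absolute logarithmic height. The Weil functions $\lambda_{H,v}$ are normalized in §2.

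**1.1 Theorem.** *Let $H_1,\dots,H_q$ be hyperplanes of $\mathbb P^n$, defined over $K$ and in general position, and let $\epsilon>0$. For all but finitely many points $P\notin\bigcup H_i$ of degree $\delta$ over $K$, and for every choice of conjugates $P_v$ of $P$,*
$$\sum_{v\in S}\sum_{i=1}^q\lambda_{H_i,v}(P_v)\le \big(n(\delta+1)+\epsilon\big)\,h_K(P).$$
*For every $n$ and $\delta$, the statement becomes false, already over $\mathbb Q$, if $n(\delta+1)$ is replaced by a smaller number.*

The full statement, Theorem 2.1, treats hypersurfaces on any projective variety and allows $t$ conjugates at each place. The exponent above then becomes $n(\delta+t)$. On the line this gives:

**1.2 Corollary.** *Let $t\le\delta$, let $\alpha_1,\dots,\alpha_t\in\mathbb C$ be algebraic, and let $\varphi_i\ge0$ satisfy $\sum\varphi_i>\delta+t$. Only finitely many algebraic numbers $\xi$ of degree $\delta$ have distinct conjugates $\xi_1,\dots,\xi_t$ with*
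$$|\alpha_i-\xi_i|\le M(\xi)^{-\varphi_i}\qquad(1\le i\le t),$$
*where $M$ is the Mahler measure.*

*Proof:* Let $K$ be a Galois number field containing the $\alpha_i$, and $S$ its set of infinite places. Apply 2.1 on $\mathbb P^1$, with $m=1$, to the distinct conjugates of the $\alpha_i$ and to the cycle $z$ of conjugates of $\xi$. Both sets are defined over $\mathbb Q$, so the inequalities are seen at every place of $S$. The left side of 2.1 is thus at least $\sum\varphi_i\log M(\xi)-O(1)$, while $h(z)=\log M(\xi)$. Northcott's theorem concludes. ∎

For such systems the theorem of Ru and Wong gives the threshold $2\delta$ (cf. [Ev]).

If finitely many hyperplanes may be discarded, no relation is needed between the linear forms used at different places.

**1.3 Theorem.** *For $v\in S$ let $L_{v,0},\dots,L_{v,n}$ be independent linear forms over $K$ in $n+1\ge 2$ variables, and let $\epsilon>0$. The points $P\in\mathbb P^n$ of degree $\delta$ over $K$ which have conjugates $P_v$ with*
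$$\sum_{v\in S}\sum_{i=0}^n\lambda_{L_{v,i},v}(P_v)>\big((n+1)\delta+\epsilon\big)\,h_K(P)$$
*lie in finitely many hyperplanes.*

We do not determine the best exponent in 1.3: by 5.2 it lies between $(n+1)(\delta+1)/2$ and $(n+1)\delta$. Nor do we prove 1.3 with several conjugates at one place. All the results are ineffective.

The Diophantine input is the Subspace Theorem, together with its consequence for Chow weights due to Faltings–Wüstholz [FW] and Evertse–Ferretti [EF]. The passage to norms is that of [Le], and the way weights are combined with Liouville's inequality is Nochka's. The main new step is the construction of the weights, in §3.

Here is the idea of the proof of 1.1. The norms of the $q$ linear forms at $P$ are the coordinates of a *rational* point $y$. It lies on a variety $Y$ where at most $n\delta$ coordinates vanish together. One conjugate accounts for at most $n$ small coordinates at a given place.

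Suppose that each place makes its coordinates of relative size $e^{-\gamma h(y)}$, with $\gamma$ small, and that different places use disjoint sets of coordinates. Group the places into blocks, each involving more than $n\delta$ and at most $n\delta+n$ coordinates. The coordinates of a block have no common zero on $Y$, which forces the Chow weights of the block to add up to at least $\gamma$. The theorem of Faltings and Wüstholz allows a total of at most $1$. So there are at most $1/\gamma$ blocks, and the exponent $n\delta+n$ appears.

In general the sets overlap. We then cut $Y$ successively by the sets of coordinates which contribute least, and keep the resulting cycles in place of Nochka's linear subspaces.

## 2 Notation and statement of the main theorem.

For each place $v$ of $K$, above the place $p$ of $\mathbb Q$, we fix an extension $|\cdot|_v$ to $\overline K$. It is normalized to equal $|\cdot|_p^{[K_v:\mathbb Q_p]/[K:\mathbb Q]}$ on $\mathbb Q$. Put $\|x\|_v=\max_i|x_i|_v$. For a hypersurface $D$ with equation $F$, put
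$$\lambda_{D,v}(P)=\lambda_{F,v}(P)=\frac1{\deg F}\log\frac{\|P\|_v^{\deg F}}{|F(P)|_v}.$$
This function is bounded below.

A *cycle of degree $\delta$* is a sum $z=P_1+\dots+P_\delta$ of $\overline K$-points which is invariant under $\mathrm{Gal}(\overline K/K)$. Its height is $h(z)=\sum_j h(P_j)$. If $D$ is defined over $K$ and $z$ avoids $D$, the product formula gives
$$\sum_{v\in S}\sum_j\lambda_{D,v}(P_j)\le h(z)+O(1).\tag{1}$$

We shall use the following standard fact. If $s_1,\dots,s_r$ generate a line bundle on a projective $K$-scheme, then every section $s$ satisfies
$$|s|_v\le C_v\max_i|s_i|_v\tag{2}$$
at all $\overline K$-points. In particular, two generating systems define the same local norms up to bounded factors. They also define the same height up to $O(1)$.

**2.1 Theorem.** *Let $X$ be a closed subvariety of a projective space and $D_1,\dots,D_q$ hypersurfaces, all defined over $K$. Suppose that no point of $X(\overline K)$ lies on more than $m\ge1$ of the $D_i$. Let $1\le t\le\delta$ and $\epsilon>0$. Then all cycles $z=P_1+\dots+P_\delta$ on $X\setminus\bigcup D_i$ satisfy*
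$$\sum_{v\in S}\ \max_{|J|=t}\ \sum_{j\in J}\sum_{i=1}^q\lambda_{D_i,v}(P_j)\le\big(m(\delta+t)+\epsilon\big)\,h(z)+O(1),$$
*where $J$ runs over the subsets of $\{1,\dots,\delta\}$.*

The inequality in 1.1 is the case $X=\mathbb P^n$, $m=n$, $t=1$, together with Northcott's theorem.

We recall the Subspace Theorem of Schmidt and Schlickewei ([Sc2], [Sl1]).

**2.2 Theorem.** *For $v\in S$ let $\ell_{v,0},\dots,\ell_{v,R}$ be independent linear forms over $K$ in $R+1$ variables, and let $\epsilon>0$. Outside finitely many $K$-hyperplanes, the points $y\in\mathbb P^R(K)$ satisfy $\sum_{v,a}\lambda_{\ell_{v,a},v}(y)\le(R+1+\epsilon)h(y)$.*

Section 3 prepares the proof of 2.1, and section 4 that of 1.3. Optimality is shown in §5.

## 3 Weights.

Let $W\subset\mathbb P^{q-1}_{\overline K}$ be an irreducible variety of dimension $r$. Its Chow form $F_W(u_0,\dots,u_r)$ has degree $\deg W$ in each block $u_j=(u_{j1},\dots,u_{jq})$. For $c\in\mathbb R^q_{\ge0}$, the *Chow weight* $e_W(c)$ is the largest weight of a monomial of $F_W$, when $u_{ji}$ has weight $c_i$. Thus $e_W(c)\ge0$, and for $\mathbf 1=(1,\dots,1)$ we have
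$$e_W(\mathbf 1)=(r+1)\deg W.$$
We put $\bar e_W=e_W/e_W(\mathbf 1)$. For a real effective cycle $Z=\sum z_W[W]$, whose components may have different dimensions, we put $e_Z=\sum z_We_W$.

The following theorem is proved in [EF], by applying the Subspace Theorem to monomials of large degree. See also [FW, §9].

**3.1 Theorem.** *Let $Y\subset\mathbb P^{q-1}$ be a geometrically irreducible $K$-variety of positive dimension. Let $c_v\in\mathbb R_{\ge0}^q$ satisfy $\sum_{v\in S}\bar e_Y(c_v)>1$. Then the points $y\in Y(K)$ with*
$$\log\frac{\|y\|_v}{|y_i|_v}\ge c_{v,i}\,h(y)\qquad(v\in S,\ 1\le i\le q)$$
*are not Zariski dense in $Y$.*

Write $\Pi_i$ for the hyperplane $y_i=0$.

**3.2 Lemma.** *If $W\not\subset\Pi_i$, then*
$$e_W(c)\ge c_i\deg W+e_{W\cdot\Pi_i}(c),$$
*with equality for $c=\mathbf 1$. Here $W\cdot\Pi_i$ is the intersection cycle, which is zero if $W$ is a point.*

*Proof:* The coefficient of $u_{0i}^{\deg W}$ in $F_W$ is obtained by specializing $u_0$ to the equation of $\Pi_i$. It is therefore the Chow form of $W\cdot\Pi_i$, or a nonzero constant if $r=0$. The largest weight of a product of polynomials is the sum of their largest weights, and the inequality follows. For $c=\mathbf 1$ it reads $(r+1)\deg W=\deg W+r\deg W$. ∎

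**3.3 Proposition.** *Let $Y\subset\mathbb P^{q-1}_{\overline K}$ be an irreducible variety, no point of which has more than $m$ zero coordinates. Let $s\ge1$. There are real numbers $\theta>0$ and $\omega_1,\dots,\omega_q\in[0,\theta]$ such that:*

(a) *$\bar e_Y(c)\ge\sum_i\omega_ic_i$ for every $c\in\mathbb R_{\ge0}^q$ with at most $s$ nonzero entries;*

(b) *$1+\sum_i(\theta-\omega_i)\le(m+s)\,\theta$.*

*Proof:* Let $\mathcal W$ be the smallest set of varieties which contains $Y$ and, with any $W$, the components of all the $W\cap\Pi_i$. It is finite. In this proof, cycles are real, effective, and have their components in $\mathcal W$.

A *reduction* of a cycle $Z$ is a pair $(a,Z')$, where $a\in\mathbb R^q_{\ge0}$ and $Z'$ is a cycle supported in the support of $Z$, such that
$$a\cdot c+e_{Z'}(c)\le e_Z(c)\quad\text{for all }c\in\mathbb R^q_{\ge0},\quad\text{with equality for }c=\mathbf 1.$$
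The reductions of $Z$ form a closed convex set containing $(0,Z)$. The equality at $\mathbf 1$ shows that this set is bounded. For a nonempty $T\subset\{1,\dots,q\}$ we may therefore define
$$\theta_Z(T)=\max\Big\{\min_{i\in T}a_i\ :\ (a,Z')\text{ a reduction of }Z,\ a_i=0\text{ for }i\notin T\Big\}.$$
Since $e_{Z'}(c)\ge0$, we have
$$e_Z(c)\ge\theta_Z(T)\sum_{i\in T}c_i.\tag{3}$$

*Claim.* Suppose that $\theta_Z(T')>\theta_Z(T)$ for every nonempty $T'\subsetneq T$. Let $(a,Z')$ attain the maximum $\vartheta=\theta_Z(T)$. Then, for every $j\in T$, we have $a_j=\vartheta$ and $Z'$ is supported in $\Pi_j$.

Suppose first that $a_j>\vartheta$. If $T=\{j\}$ this is absurd. Otherwise let $(b,Z'')$ attain $\theta_Z(T\setminus\{j\})$. For small $\eta>0$, the reduction $(1-\eta)(a,Z')+\eta(b,Z'')$ has all its entries in $T$ larger than $\vartheta$, and its other entries zero. This contradicts the definition of $\vartheta$. So $a_j=\vartheta$ for *every* maximizing reduction.

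Suppose next that a component $W\not\subset\Pi_j$ occurs in $Z'$ with coefficient $z>0$. Replace $z[W]$ by $z\,W\cdot\Pi_j$, and add $z\deg W$ to $a_j$. By 3.2 the result is again a maximizing reduction, now with $a_j>\vartheta$. We have just excluded this, and the claim is proved.

Start from $Z_0=[Y]/e_Y(\mathbf 1)$ and $R_0=\emptyset$. Suppose that $Z_{l-1}$ is nonzero and supported in $Y\cap\bigcap_{i\in R_{l-1}}\Pi_i$. Then $|R_{l-1}|\le m$, and $R_{l-1}$ does not contain all the indices. Consider the sets $T$ disjoint from $R_{l-1}$ with $1\le|T|\le s$. Among those which minimize $\theta_{Z_{l-1}}(T)$, choose one, $T_l$, of least cardinality, and call the minimum $\theta_l$. Put $R_l=R_{l-1}\cup T_l$. The claim provides a cycle $Z_l$, supported in $Y\cap\bigcap_{i\in R_l}\Pi_i$, such that
$$e_{Z_{l-1}}(c)\ge\theta_l\sum_{i\in T_l}c_i+e_{Z_l}(c),\tag{4}$$
with equality for $c=\mathbf 1$.

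The sets $R_l$ increase strictly, so we reach a first index $L$ with $Z_L=0$. Then
$$\sum_{l=1}^L\theta_l|T_l|=1,\qquad\sum_{l=1}^L|T_l|=|R_{L-1}|+|T_L|\le m+s.$$
Let $\theta=\theta_k$ be the largest of the $\theta_l$. It is positive. Put $\omega_i=\theta_l$ if $i\in T_l$ with $l<k$, and $\omega_i=\theta$ if $i\notin R_{k-1}$.

Let $c$ have at most $s$ nonzero entries, and let $T$ be the part of its support outside $R_{k-1}$. If $T\ne\emptyset$, then $\theta_{Z_{k-1}}(T)\ge\theta$ by the choice of $T_k$. So (4) for $l<k$, followed by (3), gives (a). Finally
$$1+\sum_i(\theta-\omega_i)=\sum_{l\ge k}\theta_l|T_l|+\theta\sum_{l<k}|T_l|\le(m+s)\,\theta,$$
which is (b). ∎

**3.4 Theorem.** *Let $Y\subset\mathbb P^{q-1}_{\overline K}$ be a closed set, no point of which has more than $m$ zero coordinates. Let $s\ge1$ and $\epsilon>0$. The $K$-rational points $y\in Y$ with nonzero coordinates satisfy*
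$$\sum_{v\in S}\ \max_{|I|\le s}\ \sum_{i\in I}\log\frac{\|y\|_v}{|y_i|_v}\le(m+s+\epsilon)\,h(y)+O(1).$$

*Proof:* The numbers $\log(\|y\|_v/|y_i|_v)$ are nonnegative. For fixed $i$, their sum over all places is $h(y)$. So if the theorem fails, there is a sequence of points with $h(y)\to\infty$ for which the left side exceeds $(m+s+\epsilon)h(y)$.

Replace $Y$ by a minimal closed subset containing infinitely many terms, and keep only those terms. Now $Y$ is irreducible, of positive dimension, and every infinite subsequence is dense in it. In particular it is defined over $K$.

Pass to a subsequence on which the maximizing sets $I_v$ are constant and the ratios $h(y)^{-1}\log(\|y\|_v/|y_i|_v)$ converge. For $i\in I_v$, let $c_{v,i}$ be the limit multiplied by a fixed number slightly less than $1$. For $i\notin I_v$ put $c_{v,i}=0$. Then all but finitely many terms satisfy the inequalities of 3.1, and the numbers $\mu_i=\sum_vc_{v,i}$ satisfy
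$$\mu_i\le1,\qquad\sum_i\mu_i>m+s.$$
By 3.3(a) and 3.1 we have $\sum_i\omega_i\mu_i\le\sum_v\bar e_Y(c_v)\le1$. By 3.3(b),
$$\theta\sum_i\mu_i=\sum_i\omega_i\mu_i+\sum_i(\theta-\omega_i)\mu_i\le1+\sum_i(\theta-\omega_i)\le(m+s)\,\theta.$$
This is a contradiction. ∎

## 4 Invariant sections.

This section is needed only for 1.3. As in [CZ], we shall apply 2.2 to bases adapted to filtrations of a space of sections.

Let $V$ be the space of linear forms over $K$. Give the forms $L_{v,i}$ of 1.3 weights $c_{v,i}\ge0$. This defines one decreasing filtration of $V$ for each $v\in S$. Subspaces, quotients and tensor powers inherit filtrations.

The *slope* of a nonzero filtered space is the sum over $v$ of the mean weight of a basis adapted to the $v$-th filtration. The space is *semistable* if no subspace has larger slope. Tensor products of semistable spaces are semistable ([FW, §4], [To]). Hence, if $V$ is semistable of slope $\mu$ and $T$ is a space all of whose weights are zero, then
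$$\text{every nonzero quotient of }V^{\otimes a}\otimes T\text{ has slope at least }a\mu.\tag{5}$$

**4.1 Proposition.** *Suppose that $V$ is semistable of slope $\mu$, and let $\mu'<\mu$. Let $W\subset(\mathbb P^n)^\delta$ be an integral closed $K$-subscheme of dimension $d\ge1$, no projection of which lies in a $K$-hyperplane. Suppose that a transitive group $G$ of permutations of the factors preserves $W$ and acts faithfully on it.*

*Then there are an integer $b\ge1$, a dense $G$-stable open set $W^0\subset W$, a $G$-invariant $K$-morphism $\psi:W^0\to\mathbb P^R$ with image in no $K$-hyperplane, and for each $v\in S$ independent linear forms $\ell_{v,0},\dots,\ell_{v,R}$ over $K$, such that for $w=(P_1,\dots,P_\delta)\in W^0(\overline K)$:*

(a) *$h(\psi(w))=b\delta\sum_jh(P_j)+O(1)$;*

(b) *if $x\ge0$, and if for each $v$ some $P_j$ satisfies $\lambda_{L_{v,i},v}(P_j)\ge c_{v,i}x$ for all $i$, then*
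$$\frac1{R+1}\sum_{v,a}\lambda_{\ell_{v,a},v}(\psi(w))\ge b\mu'x-O(1).$$

*Proof:* Choose $\eta>0$ with $2\eta|S|<\mu-\mu'$, and an integer $N\ge 1$ with $N\eta\ge\max c_{v,i}$. In what follows, $(v,k)$ runs over the pairs with $v\in S$ and $k$ an integer, $1\le k\le\max_ic_{v,i}/\eta$.

Let $\mathfrak a_{v,k}$ be the ideal sheaf on $\mathbb P^n$ generated by the monomials in the $L_{v,i}$ of degree $N$ and weight at least $Nk\eta$. Its pull-back to $W$ by each projection is nonzero. Blow up the product of all these pull-backs, for all $(v,k)$. This gives a $G$-equivariant birational map $Z\to W$. On $Z$, the $j$-th pull-back of $\mathfrak a_{v,k}$ defines a Cartier divisor $E_{v,k,j}$.

Let $M$ be the pull-back of $\mathcal O(N,\dots,N)$. Each $M-E_{v,k,j}$ is generated by global sections. Since $G$ is transitive, the number
$$\phi_{v,k}=(M-E_{v,k,j})^d/M^d$$
does not depend on $j$.

*A lower bound for the $\phi_{v,k}$.* Let $A_l\subset H^0(Z,lM)$ be the space of restrictions of forms of multidegree $(lN,\dots,lN)$. Its dimension is asymptotic to $l^dM^d/d!$. It is a quotient of $V^{\otimes lN}\otimes T$, where $V^{\otimes lN}$ accounts for the first factor and $T$ for the others.

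Take a monomial in the $L_{v,i}$ of degree $lN$ and weight at least $lN(k+1)\eta$. Order its factors by weight and deal them in turn into $l$ piles. The weights of the piles differ by at most $N\eta$, so each pile has weight at least $Nk\eta$. Thus the part of $A_l$ of $v$-weight at least $lN(k+1)\eta$ lies in $H^0(Z,l(M-E_{v,k,1}))$.

By the asymptotic Riemann–Roch formula for nef bundles [La, §1.4], this part has relative dimension at most $\phi_{v,k}+o(1)$. So the mean $v$-weight of $A_l$ is at most $lN\eta\,(2+\sum_k\phi_{v,k}+o(1))$. Now (5) gives
$$\eta\sum_{v,k}\phi_{v,k}\ge\mu-2\eta|S|>\mu'.\tag{6}$$

*Symmetrization.* The bundle $N_{v,k}=\delta M-\sum_jE_{v,k,j}$ is a $G$-stable subsheaf of $\delta M$. It is the sum of the $\delta$ nef bundles $M-E_{v,k,j}$. For nef bundles, the $d$-th root of the top self-intersection is superadditive, by the Khovanskii–Teissier inequalities [La, §1.6]. This applies to $Z$, since its geometric components are conjugate. Therefore
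$$N_{v,k}^d\ge\phi_{v,k}\,(\delta M)^d.$$
Put
$$U=H^0(Z,l\delta M)^G,\qquad U_{v,k}=H^0(Z,lN_{v,k})^G.$$
For each $v$, the $U_{v,k}$ form a decreasing chain of subspaces of $U$. When $|G|$ divides $l$, these bundles descend to nef bundles on $Z/G$. Riemann–Roch there shows that $\dim U_{v,k}/\dim U$ tends to $N_{v,k}^d/(\delta M)^d$. By (6) we can fix $l$ with
$$\eta\sum_{v,k}\frac{\dim U_{v,k}}{\dim U}>\mu'.\tag{7}$$

*Estimates.* Put $b=lN$. For every $L\in V$, the space $U$ contains $\prod_jL(P_j)^{b\delta}$, so it has no base point. Let $\psi$ be the morphism defined by a basis of $U$, restricted to the open set $W^0$ over which $Z\to W$ is an isomorphism. Then (a) holds.

The bundle $lN_{v,k}$ is generated by products of linear forms which contain, for each $j$, $l$ of the generators of $\mathfrak a_{v,k}$ evaluated at $P_j$. Under the hypothesis of (b), inequality (2) therefore gives, for nonzero $\ell\in U_{v,k}$,
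$$\lambda_{\ell,v}(\psi(w))\ge bk\eta\,x-O(1).$$
Take for $(\ell_{v,a})_a$ a basis of $U$ adapted to the chain $(U_{v,k})_k$. Summing these inequalities and using (7), we obtain (b). ∎

## 5 Extremal points.

**5.1 Proposition.** *Suppose that $t$ divides $\delta$, and let $K$ be the field of $t$-th roots of unity. For every $n$, there are a set $S$ and hyperplanes of $\mathbb P^n_K$ in general position for which the constant $n(\delta+t)$ in 2.1 cannot be lowered. This holds even for cycles formed by the conjugates of a single point.*

*Proof:* Put $e=\delta/t$ and $a_l=l^t$ for $1\le l\le e+1$. Let $\Lambda_l\in\mathbb Q[x]$ be the Lagrange polynomials of degree $e$ for these nodes. Fix a prime $p>\max(t,a_{e+1})$ such that, for $g=x^e-p$, all the numbers
$$g(a_l)\qquad\text{and}\qquad\kappa_l=g'(a_l)-g(a_l)\Lambda_l'(a_l)$$
are nonzero. Every large $p$ will do, because $g'(a_l)$ is nonzero and independent of $p$. Then fix distinct primes $p_1,\dots,p_{e+1}>p$ at which all the $\kappa_l$ are units. Let $S$ consist of the places above them.

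For large $B$, choose a power $u_l$ of $p_l$ with $\log u_l=B+O(1)$, congruent to $1$ modulo $p^2$ and modulo every $p_{l'}$ with $l'\ne l$. Put
$$f=\sum_l u_l\,g(a_l)\,\Lambda_l .$$
Then $f\equiv g$ modulo $p^2$. So $f(x^t)$ is an Eisenstein polynomial of degree $\delta$ at $p$. It is irreducible over $K$, where $p$ is unramified. Its coefficients have bounded denominators and size $O(\exp B)$. Hence the cycle $z$ of its roots has $h(z)\le B+O(1)$.

We have $f(a_l)=u_lg(a_l)$ and $f'(a_l)\equiv\kappa_l$ modulo $p_l$. Let $v\mid p_l$ and $\zeta^t=1$. By Hensel's lemma, $f(x^t)$ has a root $\xi$ with
$$0<|\xi-\zeta l|_v\le|u_l|_v .$$
The $t$ values of $\zeta$ give $t$ distinct roots. Moreover $\sum_{v\mid p_l}\log|u_l|_v^{-1}=B+O(1)$.

Embed the $x$-line linearly in $\mathbb P^n$. Through each of the $\delta+t$ points $\zeta l$ choose $n$ hyperplanes over $K$ not containing the line, so that all of them are in general position. This can be done one hyperplane at a time, because the point in question lies on fewer than $n$ of those already chosen. The left side of 2.1 is then at least $n(\delta+t)B-O(1)$. Let $B\to\infty$. ∎

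The case $t=1$ is the optimality assertion of 1.1.

**5.2 Remark.** Take $t=1$ and $\xi$ a root of $f$, and put $P=(1:\xi:\dots:\xi^n)$. At $p_l$ use the linear forms whose values are $(\xi-l)^i$, $0\le i\le n$. The sum in 1.3 is at least $\frac{n(n+1)}2(\delta+1)B-O(1)$, while $h_K(P)\le nB+O(1)$. A hyperplane contains at most $n$ of these points. So the exponent in 1.3 cannot be smaller than $(n+1)(\delta+1)/2$.

## 6 Proof of the main theorems.

*Proof (of 2.1):* If $q\le m\delta$, the result follows from (1). Suppose $q>m\delta$. Replacing the equations $F_i$ of the $D_i$ by powers does not change the Weil functions, so we may assume that they have the same degree $d$. Put
$$y_i=\prod_{j=1}^\delta F_i(P_j)\qquad(1\le i\le q).$$
At any point of $X^\delta$, at most $m\delta$ of the $y_i$ vanish. They therefore define a morphism $X^\delta\to\mathbb P^{q-1}$. Its image $Y$ is closed, and no point of $Y$ has more than $m\delta$ zero coordinates.

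The morphism is symmetric and defined over $K$, so a cycle $z$ has an image $y\in Y(K)$. By (2),
$$h(y)=d\,h(z)+O(1),\qquad\log\frac{\|y\|_v}{|y_i|_v}=d\sum_j\lambda_{D_i,v}(P_j)+O(1).$$

Any $m+1$ of the $F_i$ generate $\mathcal O_X(d)$. By (2) again, there is a constant $C$ such that, for each $v\in S$ and each $j$, at most $m$ indices $i$ have $\lambda_{D_i,v}(P_j)>C$. Given $v$ and $J$, let $I$ collect these indices for all $j\in J$. Then $|I|\le mt$. Since Weil functions are bounded below,
$$d\sum_{j\in J}\sum_{i=1}^q\lambda_{D_i,v}(P_j)\le\sum_{i\in I}\log\frac{\|y\|_v}{|y_i|_v}+O(1).$$
It remains to apply 3.4, with $m\delta$ in place of $m$ and with $s=mt$. ∎

*Proof (of 1.3):* Take a counterexample with $n$ minimal. There is a sequence of solutions $P$ of which every hyperplane contains only finitely many. By Northcott's theorem $h(P)\to\infty$.

Scale the forms so that their Weil functions are nonnegative; this changes the sum by $O(1)$. By (1), the ratios $\lambda_{L_{v,i},v}(P_v)/h(P)$ are bounded. After passing to a subsequence we find $c_{v,i}\ge0$ with
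$$\lambda_{L_{v,i},v}(P_v)\ge c_{v,i}\,h(P),\qquad\mu:=\frac1{n+1}\sum_{v,i}c_{v,i}>\delta^2 .$$
Fix $\mu'$ with $\delta^2<\mu'<\mu$, and filter $V$ as in §4.

*The space $V$ is semistable.* Suppose that a nonzero $V'\subsetneq V$ has slope larger than $\mu$. Let $P'$ be the image of $P$ under the projection defined by a basis of $V'$. Let $(L'_{v,i})_i$ be bases of $V'$ adapted to its filtrations, and put
$$\beta=\sum_{v\in S}\log\frac{\|P_v\|_v}{\|P'_v\|_v}.$$
The analogous sum over all places and all conjugates equals $\delta(h(P)-h(P'))$. Its terms are bounded below by constants, almost all zero. So $\beta\le\delta(h(P)-h(P'))+O(1)$ and $h(P')\le h(P)+O(1)$. It follows that
$$\frac1{\dim V'}\sum_{v,i}\lambda_{L'_{v,i},v}(P'_v)\ge\mu h(P)-\beta-O(1)\ge\mu'h(P')+(\mu-\mu')h(P)-O(1).$$
If $\dim V'=1$, the left side is constant, which is absurd. Otherwise, since $P'$ has degree at most $\delta$, the minimality of $n$ confines the $P'$ to finitely many hyperplanes. The same then holds for the $P$, contrary to their choice.

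*The variety $W$.* The conjugates of $P$ form a $K$-point $z$ of the symmetric power $(\mathbb P^n)^\delta/\mathfrak S_\delta$. After passing to a subsequence, the $z$ lie on an integral closed subscheme $Y$ of positive dimension, and each proper closed subset of $Y$ contains only finitely many of them.

Let $W$ be a $K$-irreducible component of the inverse image of $Y$ in $(\mathbb P^n)^\delta$, and let $G\subset\mathfrak S_\delta$ be its stabilizer. The conjugates of $P$ are distinct, so $W\to Y$ is a $G$-torsor over a dense open set. Thus $G$ acts faithfully. For almost every $P$, some ordering $w$ of its conjugates lies in $W$, and $\mathrm{Gal}(\overline K/K)$ acts on $w$ through $G$. As the Galois group permutes the conjugates transitively, $G$ is transitive. A $K$-hyperplane containing a projection of $W$ would contain almost all the $P$, so there is none.

*Conclusion.* Apply 4.1 with $x=h(P)$. Almost all the $w$ lie in $W^0$. The points $\psi(w)$ are $K$-rational, because $\psi$ is $G$-invariant, and every $K$-hyperplane contains $\psi(w)$ for only finitely many $P$. By 4.1(a) their height is $b\delta^2h(P)+O(1)$. So 4.1(b) and 2.2 give, for every $\epsilon'>0$ and almost every $P$,
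$$b\mu'h(P)\le(1+\epsilon')\,b\delta^2h(P)+O(1).$$
This contradicts $\mu'>\delta^2$. ∎
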